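\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\SLE}{\mathsf{SLE}}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cZ}{\mathcal{Z}}

\title{Pairing probabilities in the critical Ising model\\ with free boundary conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute the scaling limits of all pairing probabilities of the critical Ising model with free boundary conditions, in a polygon with any even number of sides. Equivalently, we find the joint law of the connections that plus clusters make between $N$ boundary arcs. The probabilities solve an explicit triangular linear system whose data are Coulomb gas integrals with both kinds of screening charges. The proof turns these integrals into a vector-valued martingale for the exploration tree of the model.
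\end{abstract}

\section{Introduction}

Divide the boundary of a planar domain into $2N$ arcs, labelled alternately $+$ and $-$, and ask which $+$ arcs are joined by $+$ spins in the critical Ising model. The answer is encoded by a planar pairing of the $2N$ division points. If the spins on each arc are fixed to equal its label, the pairing probabilities converge to ratios of multiple $\SLE(3)$ partition functions. This was proved by Peltola and Wu~\cite{PW}, and Karrila~\cite{Kar} gave a short proof based on the convexity of local multiple SLEs. For other models see~\cite{Dub,FPW,FLPW}.

The question was originally posed with \emph{free} boundary conditions, where the labels have no influence on the measure. Langlands, Lewis and Saint-Aubin~\cite{LLS} observed numerically that such crossing probabilities are conformally invariant. Benoist, Duminil-Copin and Hongler~\cite{BDH} proved this, without obtaining a formula. For quadrilaterals, Lapalme and Saint-Aubin~\cite{LS} predicted a sixth-order differential equation and selected a solution by a numerical fit, and Izyurov~\cite{Izy} computed a crossing probability with one free side. We know of no formula or prediction for free polygons with six or more sides. The arguments of~\cite{PW,Kar} do not apply to them, since the interfaces keep touching the boundary and cut the polygon into pieces with new boundary conditions.

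In this paper we solve the free problem for every $N$. Put $n=2N-1$. Let $\Omega$ be a Jordan domain with boundary points $p_0,\dots,p_n$ in counterclockwise order. Map it conformally onto the upper half-plane $\mathbb H$, sending $p_0$ to $\infty$ and $p_1,\dots,p_n$ to $x_1<\dots<x_n$. Let $\LP_N$ be the set of planar pairings of $\{0,\dots,n\}$, whose pairs we call \emph{links}. Let $\alpha^\delta\in\LP_N$ be the pairing formed by the free critical Ising model with mesh $\delta$ (see Appendix~\ref{app}).

Fix a point $o\in\mathbb H$ and a set $S\subset\{1,\dots,n\}$ with $|S|=N$. We integrate over real variables $t_0<x_1<t_1<\dots<x_n<t_n$ and, for each $j\in S$, over a variable $z_j$ running along the segment from $x_j$ to $o$. List all points in the order
\[
t_0,\ x_1,\ z_1,\ t_1,\ x_2,\ z_2,\ \dots,\ x_n,\ z_n,\ t_n,\ o,
\]
skipping $z_j$ when $j\notin S$. Give them the \emph{charges} $e(x_j)=e(o)=-1$, $e(t_k)=3$ and $e(z_j)=-4$. With principal branches, set
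\begin{equation}\label{eq:I}
I_S=\int\prod_{p\text{ before }p'}(p'-p)^{e(p)e(p')/6}\ \prod_{k=0}^n\dd t_k\prod_{j\in S}\dd z_j .
\end{equation}
Let $\omega=\exp(-i\pi/3)$. For $S\subset\{0,\dots,n\}$ and $\alpha\in\LP_N$, put
\[
\chi_S(\alpha)=\omega^{\#\{\text{links of $\alpha$ whose smaller endpoint is in }S\}}
\]
if every link of $\alpha$ has exactly one endpoint in $S$, and $\chi_S(\alpha)=0$ otherwise.

\begin{theorem}[Pairing probabilities with free boundary conditions]\label{thm}
The integrals~\eqref{eq:I} converge absolutely and do not depend on $o$. The linear system
\begin{equation}\label{eq:sys}
I_S=\sum_{\alpha\in\LP_N}\chi_S(\alpha)\,\cZ_\alpha\qquad\text{for all }S
\end{equation}
has a unique solution, and $\cZ=\sum_\alpha\cZ_\alpha$ is a nonzero constant depending only on $N$. For every $\alpha\in\LP_N$,
\[
\mathbb P[\alpha^\delta=\alpha]\longrightarrow \cZ_\alpha(x_1,\dots,x_n)/\cZ\qquad\text{as }\delta\downarrow0 .
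\]
\end{theorem}

The system has a triangular subsystem. If $\beta\in\LP_N$ contains the link $\{0,c\}$, let $S(\beta)$ consist of $c$, the larger endpoints of the links to the left of $c$, and the smaller endpoints of the links to the right of $c$. Let $d_\beta(k)$ count the links of $\beta$, other than $\{0,c\}$, that pass between $k$ and $k+1$. For $S=S(\beta)$,
\begin{equation}\label{eq:d}
d_\beta(k)=k-2|S\cap[1,k]|\quad(k<c),\qquad d_\beta(k)=n-k-2|S\cap(k,n]|\quad(k\ge c).
\end{equation}
Hence $k-2|S\cap[1,k]|$ is nonnegative for $k<c$ and negative for $k\ge c$. So $\chi_{S(\beta)}(\alpha)\ne0$ forces $\{0,c\}\in\alpha$ and $d_\alpha\ge d_\beta$. Since $c$ and $d_\beta$ determine $\beta$, the matrix $\chi_{S(\beta)}(\alpha)$ is triangular, with powers of $\omega$ on the diagonal. For a hexagon, for example,
\begin{gather*}
\cZ_{01,25,34}=\omega^{-2}I_{123},\qquad \cZ_{01,23,45}=I_{123}+\omega^{-2}I_{124},\qquad \cZ_{03,12,45}=\omega^{-1}I_{234},\\
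\cZ_{05,14,23}=I_{345},\qquad \cZ_{05,12,34}=I_{245}-\omega I_{345}.
\end{gather*}

The proof follows the exploration tree of~\cite{BDH}. We extend~\eqref{eq:I} to partly explored polygons and show that the resulting vector is a bounded martingale which factorizes when the polygon splits. Two difficulties arise. First, general integrals of this kind contain terms that blow up when the polygon splits; the sets $S(\beta)$, with a suitable choice of $o$, avoid them. Second, the vector is not a martingale at certain boundary hits, but its image under a Temperley--Lieb generator is.

Several ingredients have a history. The two screening charges are those of Dotsenko and Fateev~\cite{DF}, and their use for $N=2$ was suggested in~\cite{LS}. The weights $\chi_S$ are of Baxter--Kelland--Wu type~\cite{BKW}, and similar triangular matrices appear in~\cite{KW}. Lemmas~\ref{lem:anchor} and~\ref{lem:sys} adapt contour identities known for one kind of screening charge~\cite{FW,Dub,KP}. For the general method of guessing and verifying an exploration martingale, see~\cite{MW}.

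\section{Solving the pairing probabilities}

We first reduce Theorem~\ref{thm} to a list of properties of the integrals, which are proved in Section~\ref{sec:lemmas}.

\subsection{The exploration tree}

\paragraph{External inputs}
An \emph{explorer} follows the interface with $+$ on its left and $-$ on its right, and bounces off the boundary so as to reach a given target. We use the following published facts.
\begin{itemize}
\item[i)] The explorers from $p_0$ to $p_1,\dots,p_n$ converge jointly in law, as curves, to the branching $\SLE(3;-\frac32,-\frac32)$. Two of its branches agree until their targets are disconnected, and then continue independently. See \cite[Theorems~4 and~6, and Section~6]{BDH}, in the arXiv numbering, and \cite[Section~7]{MSW} for the continuum tree.
\item[ii)] Every time at which a limiting branch touches $\partial\Omega$ is a limit of times at which the discrete branches do so \cite[Lemma~16]{BDH}.
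\item[iii)] With its target at $\infty$, a branch is the Loewner chain given by
\[
\dd W=\sqrt3\,\dd B-\frac32\Big(\frac1{W-L}+\frac1{W-R}\Big)\dd t,\qquad \dd L=\frac{2\,\dd t}{L-W},\qquad\dd R=\frac{2\,\dd t}{R-W},
\]
where $L\le W\le R$. The drifts are integrable, and the times with $W\in\{L,R\}$ have measure zero. The curve is continuous. It almost surely avoids any given boundary point other than its endpoints, and disconnects that point from the target. Up to a time change, its law before disconnection does not depend on the target \cite{MS,SW,BDH}.
\end{itemize}

\paragraph{States}
A \emph{state} is a simply connected domain with boundary points $W,R,x_1,\dots,x_n,L$ in counterclockwise order, with $n$ odd, taken up to conformal maps. The arc from $L$ through the tip $W$ to $R$ has been explored, and carries $+$ before $W$ and $-$ after it. The remaining boundary is free. It consists of the arcs
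\[
A_0=(R,x_1),\quad A_1=(x_1,x_2),\quad\dots,\quad A_n=(x_n,L),
\]
labelled $-,+,\dots,+$. We allow $W\in\{L,R\}$. The initial state is \emph{collapsed}: $L=W=R$.

We also allow $x_1=R$ and $x_n=L$, and call such a point \emph{virtual}. It records that the label of the adjacent free arc differs from the sign on that side of the explorer. The other $x_j$ are \emph{real}. The interfaces in a state form a pairing of $\{0,\dots,n\}$, where $0$ stands for $W$.

\paragraph{Reading the pairing from the tree}
A touch of $A_0$ or $A_n$ does not affect the pairing. A touch of $A_k$ at a point $y$, with $1\le k\le n-1$, splits the domain into two pieces. They contain $x_1,\dots,x_k$ and $x_{k+1},\dots,x_n$, and the interface from $W$ continues in the piece with an odd number of these points. Both pieces become states $X',X''$ with their tips at $y$. The even piece receives a new virtual point at $y$, linked to its tip. The old pairing is $\alpha'*\alpha''$, the union of the two new pairings with this extra link deleted.

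Suppose that $x_1=R$ is virtual. Then a touch of $A_1$ merely moves $x_1$ along with $R$. At that moment the pairing contains $\{0,1\}$. Afterwards, the explored path joins $W$ to $x_1$ outside the remaining domain. The pairing at the touch is therefore obtained from the later pairing by the Temperley--Lieb map $E_R$. This map replaces two links $\{0,a\},\{1,b\}$ by $\{0,1\},\{a,b\}$, and fixes every pairing containing $\{0,1\}$. We define $E_L$ in the same way, with $n$ in place of $1$. We extend $*$ bilinearly, and $E_R$ and $E_L$ linearly, to vectors indexed by pairings.

A \emph{stage} runs until the first touch of an arc with real points on both sides. New stages then start in both pieces. We stop when a piece has only one real point. In that case either $n=1$, or $n=3$ and $W$ is at a virtual point, so the pairing is known. We call these states \emph{trivial}.

The first stage has no virtual points. Every later stage starts with $L\ne R$, so by continuity its touches alternate between left and right only finitely often. Since $E_R$ and $E_L$ are idempotent, the pairing is determined by a finite list of touches. By inputs (i)--(iii), this list converges in law. So $\alpha^\delta$ converges to the pairing read from the continuum tree by the same rules. We write $\mathsf P(X)$ for the law of the continuum pairing when a stage starts from $X$.

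\paragraph{Strip coordinates}
If $L\ne R$, place $R=0$, $L=\infty$ and $W=-w$, so that $0<x_1<\dots<x_n$. Consider the states with $x_{j+1}/x_j\ge1+\varepsilon$ for all $j$. Let $\cK_\varepsilon$ be their compactification for which all ratios of the numbers $w,x_1,\dots,x_n$ are continuous with values in $[0,\infty]$. A virtual point $x_1$ is represented by $x_1/w=x_1/x_2=0$, and a virtual point $x_n$ symmetrically.

A point of $\cK_\varepsilon$ with $x_k/w=w/x_{k+1}=0$ is \emph{split at $k$}. It determines two states $X',X''$ as above.

\subsection{The martingale argument}

\begin{proposition}\label{prop}
There is a function $\Pi$ on states, with values in $\mathbb C^{\LP_N}$ when $n=2N-1$, that has the following properties.
\begin{itemize}
\item[a)] It is continuous at collapsed states. There it equals the solution of~\eqref{eq:sys}, multiplied by a nonzero constant depending only on $N$.
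\item[b)] It extends continuously to every $\cK_\varepsilon$.
\item[c)] If $W$ is at a virtual point, then $\Pi$ is supported on the pairings that link these two points. At a split point, $\Pi=\Pi(X')*\Pi(X'')$. On trivial states, $\Pi=\mathsf P$.
\item[d)] Along an explorer, $\Pi(X_t)$ is a local martingale until the first touch of $A_1\cup\dots\cup A_{n-1}$.
\item[e)] If $x_1$ is virtual, then $E_R\Pi(X_t)$ is a local martingale until the first touch of $A_2\cup\dots\cup A_{n-1}$. The symmetric statement holds for $E_L$.
\end{itemize}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm}]
The claims about the integrals and the solvability of~\eqref{eq:sys} are proved in Sections~\ref{sec:def} and~\ref{sec:contour}. By (a), the rest follows once we show that $\mathsf P(X)=\Pi(X)$ whenever a stage starts from $X$. We use induction on the number of real points. Part (c) covers one real point.

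Let $T$ be the end of the stage. For real $x_j$ and $x_{j+1}$, the extremal distance between $A_j$ and the explored arc decreases in time. Thus $x_{j+1}/x_j$ increases, and $X_t$ stays in a fixed $\cK_\varepsilon$. For a collapsed start we apply this from the time when $R-L$ reaches a small fixed value, and use (a) before that time. Hence $\Pi(X_t)$ is bounded.

Let $\Phi_t$ be the product of the maps $E_R$ and $E_L$ for the touches next to virtual points up to time $t$, with the most recent on the right. The initial pairing is the image under $\Phi_t$ of the pairing in $X_t$. Put
\[
Y_t=\Phi_t\,\Pi(X_t).
\]
When a new factor is appended to $\Phi_t$, it fixes $\Pi(X_t)$ by (c). So $Y$ is continuous and $Y_0=\Pi(X)$. It is a local martingale by (d) until the first factor appears, and by (e) afterwards. It is therefore a bounded martingale.

At time $T$ the curve touches an interior point $y$ of some $A_k$. As $t\uparrow T$, the unexplored domain seen from either piece converges to that piece in the Carath\'eodory sense. The tip and all marked points beyond it converge to $y$. So $X_t$ converges in $\cK_\varepsilon$ to the split point determined by the two pieces. By (b), (c), the induction hypothesis and the independence of the branches,
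\[
\Pi(X)=\mathbb E\big[\Phi_T\big(\Pi(X')*\Pi(X'')\big)\big]=\mathbb E\big[\Phi_T\big(\mathsf P(X')*\mathsf P(X'')\big)\big]=\mathsf P(X).
\]
In particular $\sum_\alpha\Pi_\alpha=1$, so $\cZ$ is a nonzero constant.
\end{proof}

\section{The Coulomb gas lemmas}\label{sec:lemmas}

This section proves Proposition~\ref{prop}. We write $\mathrm B$ for the Beta function and put
\[
h(e)=\frac{e(e+1)}{12},\qquad\text{so that}\qquad h(e+e')=h(e)+h(e')+\frac{ee'}6 .
\]
We have $h(-1)=0$, $h(3)=h(-4)=1$, $h(-\frac32)=h(\frac12)=\frac1{16}$, and $h(e)=h(-1-e)$.

\subsection{The integrals for a general state}\label{sec:def}

Take a state without virtual points, in coordinates where $W<R<x_1<\dots<x_n<L$. Put $x_0=W$, and let $S\subset\{0,\dots,n\}$ have $N$ elements. We use the list
\[
W,\ z_0,\ R,\ t_0,\ x_1,\ z_1,\ t_1,\ \dots,\ x_n,\ z_n,\ t_n,\ L,\ o,
\]
with $t_k\in A_k$ and the new charges $e(W)=2$ and $e(R)=e(L)=-\frac32$. Define the integrand $F$ and the integral $I_S$ as in~\eqref{eq:I}, with three conventions.
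\begin{itemize}
\item The three pairs within $\{L,W,R\}$ are omitted.
\item The factor for the pair $\{z_0,R\}$, whose exponent is $1$, is $z_0-R$.
\item The singularity $(z_0-W)^{-4/3}$ is integrated as a finite part. That is, we insert $((z-W)/(z-o))^s$ for every variable $z$, and continue analytically from $s\in(\frac13,\frac12)$ to $s=0$.
\end{itemize}

The total charge is $-1$, and the points other than $L,W,R$ have total charge $0$. Under a M\"obius map $\phi$, the integrand therefore acquires a factor $\phi'(u)^{-1}$ for each integration variable $u$, and no other factor. So $F\,\dd t\,\dd z$ is M\"obius invariant. If $0\notin S$, the dependence on $W$ is analytic along the whole explored arc, endpoints included.

\paragraph{Power counting}
Consider charged points in the unit disc. Suppose that $|p-p'|\ge\eta\max(|p|,|p'|)$ whenever the charges of $p$ and $p'$ have opposite signs. Up to a constant, we may then bound the product by replacing each $|p-p'|$ with $\max(|p|,|p'|)$. Let $Q(r)$ be the total charge in $\{|p|<r\}$. The addition formula for $h$ gives
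\begin{equation}\label{eq:rad}
\prod_{\{p,p'\}}|p-p'|^{e(p)e(p')/6}\prod_u|u|\le C\exp\Big(-\int_0^1\Big[h(Q(r))-\sum_{\substack{p\text{ fixed}\\|p|<r}}h(e(p))\Big]\frac{\dd r}r\Big).
\end{equation}
Here $u$ ranges over the integration variables, all of which have $h=1$.

Apply this around $x_j$. If $a$ variables of type $t$ and $b$ of type $z$ lie within radius $r$, then $Q=-1+3a-4b$. For integer $Q$, we have $h(Q)>0$ unless $Q\in\{0,-1\}$. Apart from $a=b=0$, the exception requires both $a\ge3$ and $b\ge2$. This does not occur in $I_S$, nor in the auxiliary integrals below. So the integrals converge absolutely near $x_j$. The singularities at $R$ and $L$ have exponent $-\frac34$, and the exponents at $o$ are positive.

\paragraph{Collapse}
Let $0\notin S$ and $W=\infty$. Up to a constant phase, $R$ and $L$ enter $F$ through
\[
\prod_p(1-p/R)^{-e(p)/4}(1-p/L)^{-e(p)/4}.
\]
For large $|t_0|$, the dependence of $F$ on $t_0$ is bounded by $C|t_0|^{-3/2}(1-t_0/R)^{-3/4}$, and similarly for $t_n$. These bounds are uniformly integrable. So the integral~\eqref{eq:I} converges absolutely, and it is the limit of $I_S$, up to that phase, as $R\to-\infty$ and $L\to\infty$.

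\subsection{Two contour identities}\label{sec:contour}

Let $t$ and $z$ have charges $3$ and $-4$, and write a Coulomb product as $G(t,z)(t-z)^{-2}$. On the diagonal, $\partial_zG=-\frac43\partial_tG$. Hence the residue at $t=z$, in either variable, is a nonzero constant times the total derivative of $G(u,u)$. The latter is the Coulomb product with a single charge $-1$ at $u$.

If $u$ runs along one of our contours, then $G(u,u)$ vanishes at both endpoints, with exponent $\frac16$, $\frac14$ or $\frac23$ in the cases below. The residue therefore integrates to zero. Its absolute integrability near $x_j$ follows as in~\eqref{eq:rad}, because the derivative costs only one power of $|u-x_j|$.

\begin{lemma}\label{lem:anchor}
If $0\notin S$, then $I_S$ does not depend on $o$.
\end{lemma}

\begin{proof}
Change the charge of $o$ to $-4$ and add a point $\tau$ of charge $3$. As a function of $\tau$, the product is single-valued off $[R,L]$, since the exponents on that interval add up to the integer $n$. It is $O(\tau^{-2})$ at infinity, and it has double poles at $o$ and at the $z_j$.

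Apply the residue theorem in $\tau$, and integrate over the other variables. The residue at $o$ gives a nonzero multiple of $\partial_oI_S$; there is no boundary term because $F$ vanishes at $z_j=o$. The residues at the $z_j$ integrate to zero.

It remains to consider the jump across the arc $A_k$. The exponents at the points to the right of $\tau$ add up to $n-k-\frac34$ if $\tau>t_k$, and to $n-k+\frac34$ if $\tau<t_k$. So the jump is $\operatorname{sgn}(\tau-t_k)$ times a function symmetric in $\tau$ and $t_k$. It integrates to zero over $A_k^2$.
\end{proof}

\begin{lemma}\label{lem:sys}
There is a unique vector $\cZ(X)=(\cZ_\alpha(X))_\alpha$ such that~\eqref{eq:sys} holds for all $S\subset\{0,\dots,n\}$ with $|S|=N$. For each index $j$, this vector is a fixed linear function of the integrals $I_S$ with $j\notin S$.
\end{lemma}

\begin{proof}
We deform the exponents to $e(p)e(p')/2\kappa$, with $\kappa$ near $3$. The charges of $W$, $R$, $L$, $x_j$, $t_k$, $z_j$, $o$ become
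\[
2,\quad-\kappa/2,\quad-\kappa/2,\quad2-\kappa,\quad\kappa,\quad-4,\quad\kappa-4 .
\]
The integrals still converge and are continuous in $\kappa$. Residues at $t=z$ are still total derivatives. Put $\lambda=4/\kappa$ and $q=\exp(i\pi\lambda)$, and define $\chi_S$ with $\omega=-1/q$. This is the original $\omega$ when $\kappa=3$.

Fix $T\subset\{0,\dots,n\}$ with $|T|=N-1$. Take the variables $t_k$, the variables $z_j$ for $j\in T$, and one more variable $z$ of charge $-4$. Modulo even integers, the exponent in $z$ is $-\lambda$ at each $x_j$, and $2\lambda$ at each $z_j$ and at $o$. The product is $O(z^{-2})$ at infinity. It is thus single-valued outside the star $\bigcup_{j=0}^n[x_j,o]$. Its integral around the star is a sum of residues at the $t_k$, and these integrate to zero.

We now compute the jumps across the star. Let $g_j$ be the branch in which $z$ is listed after $x_j$ and $z_j$, and put $H_j=j-2|T\cap[0,j-1]|$. Continuing below the real line shows that the single-valued branch equals $q^{-H_{j+1}}g_j$ in the sector between the segments $j$ and $j+1$.
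\begin{itemize}
\item If $j\notin T$, then $g_{j-1}=qg_j$ on segment $j$. The jump is $(q^{-1}-q)q^{-H_j}g_j$.
\item If $j\in T$, the jump is $\pm(q-q^{-1})q^{-H_j}$ times an expression symmetric in $z$ and $z_j$. The sign depends on which of the two is closer to $x_j$. So this jump integrates to zero.
\end{itemize}
For the finite parts, we apply the residue theorem with the regulator in place and then continue to $s=0$. No pole arises there: two variables on the segment from $W$ have joint exponent $2(s-\lambda)+2\lambda=2s$. We conclude that
\begin{equation}\label{eq:rel}
\sum_{j\notin T}q^{-H_j}I_{T\cup\{j\}}=0\qquad\text{for all }T .
\end{equation}

At $q=1$, the matrix of this system is the inclusion matrix of $(N-1)$-sets in $N$-sets, which has full rank. So for all but finitely many $q$, the solution space has dimension $\binom{2N}N-\binom{2N}{N-1}=|\LP_N|$.

Each vector $(\chi_S(\alpha))_S$ solves~\eqref{eq:rel}. Indeed, nonzero terms occur only if exactly one link $\{a<b\}$ of $\alpha$ misses $T$ and all the other links meet $T$ once. Then $H_b=H_a+1$, and the two terms cancel because $\omega+q^{-1}=0$. These vectors are independent by triangularity, so they span the solution space for generic $\kappa$.

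The triangular subsystem shows that the coefficients $\cZ_\alpha$ are continuous at $\kappa=3$, so~\eqref{eq:sys} holds there too. Finally, \eqref{eq:rel} expresses any $I_S$ with $j\in S$ through sets that do not contain $j$.
\end{proof}

Taking $j=0$, we see that $\cZ(X)$ is independent of $o$, conformally invariant, and continuous at collapsed states. Passing to the collapsed limit proves the first assertions of Theorem~\ref{thm}. It also proves Proposition~\ref{prop}(a) for any nonzero normalization of $\cZ(X)$.

\subsection{The martingale equation}

\begin{lemma}\label{lem:mg}
If there are no virtual points, then $\cZ(X_t)$ is a local martingale until the first touch of $A_1\cup\dots\cup A_{n-1}$. For $n=1$, the integral $I_{\{1\}}$ is a nonzero constant $c_1$.
\end{lemma}

\begin{proof}
Let $0\notin S$. A Coulomb product over all pairs, with $e(W)=2$, is annihilated by
\[
\tfrac32\partial_W^2+\sum_{p\ne W}\Big(\frac2{p-W}\partial_p-\frac{2h(e(p))}{(p-W)^2}\Big),
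\]
as direct differentiation shows. Our $F$ is the quotient of two such products, the denominator being the product for $L,W,R$. Hence
\[
\Big[\tfrac32\partial_W^2-\tfrac32\Big(\frac1{W-L}+\frac1{W-R}\Big)\partial_W+\sum_{p\in\{L,R,o,x_1,\dots,x_n\}}\frac2{p-W}\partial_p\Big]F+\sum_u\partial_u\frac{2F}{u-W}=0 .
\]
Move the contours together with their endpoints by the flow of the vector field $2/(p-W)$, which is holomorphic near them. The logarithmic derivative of $F$ along this flow is bounded, so we may differentiate under the integral. It follows that the operator in brackets annihilates $I_S$. Other flows show in the same way that $I_S$ is smooth in the marked points.

By Lemma~\ref{lem:anchor} and M\"obius invariance, this says that the generator of the explorer annihilates $I_S$. The function $I_S$ is smooth also at $W\in\{L,R\}$. It\^o's formula and input (iii) give the martingale property.

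Now let $n=1$ and send $x_1$ to $\infty$. Then $I_{\{1\}}=f(\xi)$ with $\xi=(R-W)/(R-L)$. Near $\xi=0$, the equation reads $f''+(\frac1{3\xi}+O(1))f'=0$. Since $f$ is smooth at $0$, it is constant.

To evaluate it, take $W=R=0$, $x_1=1$, $L=\infty$ and $o=i\rho$, and let $\rho\to\infty$. The integrand in the exponent of~\eqref{eq:rad} is $h(Q)-\frac1{16}$. For $1<r<\rho$ it is positive unless $z_1$ is inside and $t_1$ is outside. For $r>\rho$ it is positive unless $t_1$ is inside. So $z_1$ stays at scale $1$ and $t_1$ at scale $\rho$. Dominated convergence gives $|c_1|=\mathrm B(\frac14,\frac14)\gamma_0$, where
\[
\gamma_0=\int_0^1\dd t\int_1^\infty\dd z\ t^{1/4}(1-t)^{-1/2}z^{-1/3}(z-1)^{2/3}(z-t)^{-2}>0.\qedhere
\]
\end{proof}

We now put $\gamma=\mathrm B(\frac14,\frac12)\gamma_0$ and define
\[
\Pi(X)=\frac{\cZ(X)}{c_1\gamma^{N-1}} .
\]

\subsection{Degenerations}

\begin{proof}[Proof of Proposition~\ref{prop}(b)]
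By triangularity it suffices to treat $I_S$ for $S=S(\beta)$. Let $\{0,c\}\in\beta$. We use strip coordinates and choose $o=ix_c$. Let $z_j$ follow the quarter circle from $x_j$ to $ix_j$, and then the imaginary axis to $o$. These contours are limits of disjoint contours homotopic to the original ones, and the branch is defined by continuity. Their overlaps are harmless because the exponent between two $z$'s is positive.

Pairs of opposite charge satisfy the hypothesis of~\eqref{eq:rad}, with $\eta$ depending on $\varepsilon$, except within the groups $\{x_j,t_{j-1},t_j,z_j\}$. Let $\Lambda$ be the product of
\[
\big(|p-p'|/\max(|p|,|p'|)\big)^{e(p)e(p')/6}
\]
over the pairs in these groups. By the local power counting at $x_j$, the function $\Lambda$ is uniformly integrable on windows of unit size, for the measure $\prod|\dd u|/|u|$. The computation behind~\eqref{eq:rad} gives
\begin{equation}\label{eq:strip}
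|F|\prod_u|u|\le C\Lambda\exp\Big(-\int_0^\infty\Big[h(Q(r))-\frac1{16}\Big]\frac{\dd r}r\Big).
\end{equation}
The term $\frac1{16}$ arises because the pair $\{W,R\}$ is omitted, and those of $R$ and $W$ within radius $r$ have total charge $-\frac32$ or $\frac12$.

Let $x_k<r<x_{k+1}$ with $k<c$; for $k=0$ read $0<r<x_1$. Put $\iota=\mathbf 1\{w<r\}$ and $\theta=\mathbf 1\{t_k<r\}$. Let $\zeta$ count the $z_j$ with $j\le k$ and $|z_j|>r$. No $z_j$ with $j>k$ lies within radius $r$. By~\eqref{eq:d},
\begin{equation}\label{eq:Q}
Q(r)=-\tfrac32+2\big(d_\beta(k)+\iota\big)+3\theta+4\zeta .
\end{equation}
If $\theta=\zeta=0$ and $d_\beta(k)+\iota\le1$, the bracket in~\eqref{eq:strip} vanishes. Otherwise $Q\ge\frac32$, and the bracket is at least $\frac14$. For $k\ge c$ we count instead the charge $-1-Q(r)$ outside radius $r$. It has the same value of $h$, and it satisfies~\eqref{eq:Q} with inside and outside exchanged.

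Assign to $z_j$ the scale $\ell=x_j$. Assign to $t_k$ the scale $\ell=x_{k+1}$ if $k<c$, and $\ell=x_k$ if $k\ge c$. The bracket is nonnegative, and it is at least $\frac14$ for all $r$ between any $|u|$ and its scale $\ell_u$. So for some $\eta'>0$,
\[
|F|\prod_u|u|\le C\Lambda\prod_u\min\big(|u|/\ell_u,\ \ell_u/|u|\big)^{\eta'} .
\]
In the variables $u/\ell_u$, the integrands are therefore uniformly integrable. Along a sequence converging in $\cK_\varepsilon$, they also converge pointwise. Indeed, each quotient $(p'-p)/\max(|p|,|p'|)$ converges, and so does the exponential in~\eqref{eq:strip}, possibly to zero. This proves (b).
\end{proof}

In particular, $\cZ$ and $\Pi$ are now defined on states with virtual points.

\begin{proof}[Proof of Proposition~\ref{prop}(c)]
Keep the preceding notation, and approach a point split at $k$. Suppose first that $k<c$. If $d_\beta(k)>0$, then by~\eqref{eq:Q} the bracket in~\eqref{eq:strip} is at least $\frac14$ for $w<r<x_{k+1}$. Hence $I_S\to0$.

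If $d_\beta(k)=0$, then $k$ is even. Consider the group consisting of $R$, $x_1,\dots,x_k$, $t_0,\dots,t_{k-1}$ and the $z_j$ with $j\le k$. These points live at scales much smaller than $w$, and their total charge is $-\frac32$. All remaining points other than $W$ live at scales much larger than $w$.

The factors between $W$ and the inner group tend to $1$, because the inner points other than $R$ have total charge zero. The outer points see the inner group as the single point $R=0$, and they see $W$ at $0$. With $S'=S\cap[1,k]$ and $S''=S\setminus S'$, we obtain
\begin{equation}\label{eq:fact}
I_S\longrightarrow J_{S'}\cdot I_{S''}(X'').
\end{equation}
Here $J_{S'}$ is the integral of the Coulomb product of the inner group alone, with its $z$'s running to $i\infty$.

For $k\ge c$ the two sides exchange roles. The limit vanishes unless $d_\beta(k)=0$. In that case it is $I_{S'}(X')$ times an integral $\tilde J_{S''}$ over the outer group. This group sees a charge $\frac12$ at $0$, and its $z$'s run to $0$. Although $o$ now lies in the inner group, it produces no extra phase, because the finite outer points have total charge zero.

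Apply these formulas to a state with $W=L=x_n$, which is split at $n-1$. The integrals with $c<n$ vanish. By triangularity, $\cZ$ is then supported on the pairings that contain $\{0,n\}$. The same argument works at $R$. Applying~\eqref{eq:fact} to the state $X'$ itself gives
\[
I_{S'\cup\{k+1\}}(X')=c_1J_{S'} .
\]
The integral $\tilde J_{S''}$ is identified in the same way.

The weight $\chi_S(\alpha'*\alpha'')$ vanishes if $d_\beta(k)>0$. If $d_\beta(k)=0$, it factorizes into the weights of the two corresponding sets. Comparing with~\eqref{eq:fact}, we get
\[
\cZ=c_1^{-1}\,\cZ(X')*\cZ(X'').
\]
The numbers of links satisfy $N'+N''=N+1$, so $\Pi=\Pi(X')*\Pi(X'')$.

It remains to check the trivial states. For $n=1$, we have $\Pi=1$ by definition. Let $n=3$, $x_1=R$ and $W=L=x_3$. In the limit $x_1\to R$, the variable $t_0$ contributes $\mathrm B(\frac14,\frac12)$, and the remaining integral is $\gamma_0$. So $J_{\{2\}}=\gamma$ and $\Pi=1$ on the only possible pairing.

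In the mirror case, $z_2$ runs to the left of $x_2$. This gives the phase $-\exp(2\pi i/3)=\omega$, so $\tilde J_{\{2\}}=\omega\gamma$. The weight of the link $\{2,3\}$ is also $\omega$, and again $\Pi=1$.
\end{proof}

\subsection{Virtual points}

\begin{proof}[Proof of Proposition~\ref{prop}(d)]
Replace each virtual point by a nearby real point; this does not change the Loewner chain. Stop the explorer before it comes within a small distance of a virtual point. Lemma~\ref{lem:mg} and part (b) give bounded martingales, which converge as the real points tend to the virtual ones. Then let the small distance tend to zero.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop}(e)]
By the same approximation, we may assume that $x_n$ is real. We will show that $E_R\cZ$ is smooth up to $W=R$. This suffices: by (d), the generator annihilates it for $L<W<R$, and It\^o's formula then carries the martingale property through the times when $W=R$.

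\emph{Step 1: moving the virtual point into the explored arc.}
Remove $x_1$ and $t_0$. Insert instead a point $W'\in(W,R)$ of charge $2$, carrying the index $1$, and let $t_1\in(R,x_2)$. Omit the pair $\{W',R\}$, and treat $z_1$ as we treated $z_0$. Call the new integrals $I'_S$. The proof of Lemma~\ref{lem:sys} applies unchanged and gives a vector $\cZ'$.

Let $1\notin S$ and $W<R$. Substituting $t_0=R+(x_1-R)v$ and using dominated convergence, we find
\[
\lim_{x_1\downarrow R}I_S=\mathrm B(\tfrac14,\tfrac12)\lim_{W'\uparrow R}I'_S .
\]
These sets determine both vectors. Hence $\cZ(X)=\mathrm B(\frac14,\frac12)\lim_{W'\uparrow R}\cZ'$.

\emph{Step 2: the action of $E_R$ on contours.}
Let $\bar\alpha$ be the pairing of $\{2,\dots,n\}$ contained in $E_R\alpha$. By triangularity, $E_R\cZ'$ is a fixed linear function of the numbers
\[
M_T=\sum_\alpha\chi_T(\bar\alpha)\cZ'_\alpha,\qquad T\subset\{2,\dots,n\},\quad|T|=N-1 .
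\]
We have
\[
\chi_T(\bar\alpha)=\chi_{T\cup\{0\}}(\alpha)+\omega^{-1}\chi_{T\cup\{1\}}(\alpha).
\]
If $\{0,1\}\in\alpha$, this is the identity $\omega+\omega^{-1}=1$. Otherwise it follows by inspecting the two links at $0$ and $1$. Thus $M_T=I'_{T\cup\{0\}}+\omega^{-1}I'_{T\cup\{1\}}$.

Deform the segment from $W$ to $o$ into $[W,W']$ followed by the segment from $W'$ to $o$. Passing above $W'$ produces the factor $\exp(4\pi i/3)=-\omega^{-1}$. The two integrals from $W'$ to $o$ therefore cancel. So $M_T$ is the integral in which one variable $z$ runs over $[W,W']$, with finite parts at both ends.

\emph{Step 3: removing a double pole.}
Put $t=t_1$ and write the integrand as $G\,(z-t)^{-2}$. The only obstacle to analyticity near $W=W'=R$ is that $z$ and $t$ can then both approach $R$. Let $p$ range over all points other than $z$ and $t$. We have
\[
\partial_t\log G=\sum_p\frac{e(p)}{2(t-p)},\qquad\partial_z\log G=-\sum_p\frac{2e(p)}{3(z-p)} .
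\]
Using $e(R)=-\frac32$, we obtain
\begin{equation}\label{eq:parts}
(4\partial_t+3\partial_z)\frac{G\,(t-R)}{(z-t)(z-R)}=\frac G{(z-t)^2}+2G\sum_{p\ne R}\frac{e(p)\,(t-R)}{(t-p)(z-p)(z-R)} .
\end{equation}
Multiply this by a smooth cutoff in $t$, equal to $1$ near $R$ and supported close to $R$, and integrate. The $z$-derivative has finite part zero. The boundary term at $t=R$ vanishes like $(t-R)^{1/4}$. In all terms supported away from $t=R$, the pole at $z=t$ is harmless.

For $t$ near $R$, we may therefore replace $G(z-t)^{-2}$ by minus the last term of~\eqref{eq:parts}, which has no pole at $z=t$. The function $G$ contains the factors $z-R$, $t-W$ and $t-W'$, and they cancel the corresponding denominators. Apart from a possible $(z-W)^{-1}$ or $(z-W')^{-1}$, the only factor that is not holomorphic in $(z,W,W')$ near $(R,R,R)$ is
\[
(W'-W)^{2/3}(z-W)^{-4/3}(W'-z)^{-4/3}.
\]
Substitute $z=W+(W'-W)v$. It follows that $(W'-W)^2M_T$ extends holomorphically to a neighbourhood of $(W,W')=(R,R)$, smoothly in the other marked points.

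Now set $W'=R$. By Step 1, $E_R\cZ(X)$ is meromorphic in $W$ at $R$. By part (b) it is bounded as $W\uparrow R$, so it is holomorphic there. This is the required smoothness.

For $E_L$, repeat the proof with $W'$ and $W$ listed after $L$. For the sets that avoid $W$, this change of order only multiplies all the weights by $\omega$.
\end{proof}

\appendix
\section{Precise definition of the model}\label{app}

We use the setting of~\cite{BDH}. Let $\Omega^\delta$ be the component of the graph $\Omega\cap\delta\mathbb Z^2$ containing a fixed interior point, and approximate each $p_j$ by a nearest boundary point. A configuration $\sigma\in\{\pm1\}^{\Omega^\delta}$ has probability proportional to
\[
\exp\Big(\beta_c\sum_{u\sim v}\sigma_u\sigma_v\Big),\qquad\beta_c=\tfrac12\log(1+\sqrt2).
\]
The sum runs over the edges inside $\Omega^\delta$, and there is no boundary term.

After sampling $\sigma$, place a layer of extra spins just outside the boundary. They equal $-$ on the arc from $p_0$ to $p_1$, equal $+$ on the next arc, and so on. The dual edges separating opposite spins form loops and $N$ interfaces ending at the marked points. Ambiguous vertices are resolved so that diagonal $+$ spins are not connected. The interfaces define $\alpha^\delta$.

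Two $+$ arcs lie in the same face of $\alpha^\delta$ exactly when a chain of $+$ paths and $+$ arcs joins them. The explorer from $p_0$ to $p_j$ is the interface obtained when the extra spins change sign only at $p_0$ and $p_j$.

\end{document}
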